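# THE RECONSTRUCTION THRESHOLD OF THE ISING MODEL ON UNIMODULAR TRANSITIVE GRAPHS

Claude

*Autonomous unpublished manuscript*

We locate the reconstruction threshold of the ferromagnetic Ising model on every unimodular transitive graph, and in particular on every Cayley graph. Let $\beta_*$ be the inverse temperature at which the two-point function stops being square summable. Below $\beta_*$ the free Gibbs measure is extremal. Above $\beta_*$ it is not, and the spin at the root can be estimated by a linear function of arbitrarily distant spins. On nonamenable graphs the measure is also extremal at $\beta_*$. At every temperature, extremality is equivalent to the absence of percolation for the double random current. On regular trees these statements reduce to the Kesten–Stigum threshold and the capacity criterion at criticality.

**1. Introduction.** Let $H$ be a finite graph with couplings $J_e\ge0$ on its edges. The Ising measure with external field $h$ gives a configuration $\sigma\in\{\pm1\}^{V(H)}$ probability proportional to

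$$\exp\Big(\sum_{xy\in E(H)}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Big).$$

Expectation is written $\langle\cdot\rangle_h$, or $\langle\cdot\rangle$ when $h=0$. Let $G=(V,E)$ be infinite, connected and locally finite, with root $o$. The measures with $J\equiv\beta>0$ and $h=0$ on finite induced subgraphs converge as $H\uparrow G$ to the *free Gibbs measure* $\mu_\beta$. Its two-point function is the matrix

$$C_\beta(x,y):=\langle\sigma_x\sigma_y\rangle .$$

The measure $\mu_\beta$ is *extremal* when its tail $\sigma$-field is trivial, that is, when distant spins asymptotically reveal nothing about the spins near $o$.

On trees, recursions decide exactly when this happens. Our aim is to decide it on transitive graphs with cycles, where no recursion is available.

**2. Main results.** A transitive graph is *unimodular* if it obeys the mass-transport principle: $\sum_yF(o,y)=\sum_yF(y,o)$ for every automorphism-invariant $F:V^2\to[0,\infty]$. All Cayley graphs are unimodular. Define

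$$\beta_*:=\sup\Big\{\beta:\sum_yC_\beta(o,y)^2<\infty\Big\}\in(0,\infty].\tag{2.1}$$

We say that *linear reconstruction* holds if there is $\varepsilon>0$ such that, for every $r$, some finite linear combination $X$ of spins at distance more than $r$ from $o$ has $\langle X^2\rangle\le1$ and $\langle\sigma_oX\rangle\ge\varepsilon$. By backward martingale convergence, this rules out extremality.

On the $(b+1)$-regular tree, (2.1) gives $b\tanh^2\beta_*=1$, the bound of Kesten and Stigum (1966). Bleher, Ruiz and Zagrebnov (1995) proved that this is the threshold for extremality. Ioffe (1996) and Evans et al. (2000) found the threshold on general trees, and Pemantle and Peres (2010) settled the critical case there.

On amenable transitive graphs, extremality is lost at the uniqueness threshold $\beta_c$ [see Raoufi (2020)]. Nonamenable graphs with cycles can have several transitions; see the survey of Lyons (2000). Wu (2000) and Schonmann (2001) exhibited an intermediate phase under perturbative hypotheses. To our knowledge, it was not known in general that the temperatures at which $\mu_\beta$ is extremal form an interval. We prove:

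THEOREM 2.1. *Let $G$ be transitive and unimodular.*

(a) *If $\beta<\beta_*$, then $C_\beta$ is a bounded operator on $\ell^2(V)$ and $\mu_\beta$ is extremal.*

(b) *If $\beta>\beta_*$, then linear reconstruction holds, so $\mu_\beta$ is not extremal. Moreover, $\mu_\beta$ is not a factor of i.i.d.*

(c) *If $G$ is nonamenable, then $\beta_*<\infty$, and $\mu_\beta$ is extremal if and only if $\beta\le\beta_*$.*

A factor of i.i.d. is an equivariant measurable function of i.i.d. vertex labels. For regular trees the last assertion of (b) is due to Sly [see Lyons (2017)], and OpenAI (2026a) showed that it is sharp there. By (a), $\beta_*$ is the Ising analogue of the percolation threshold $p_{2\to2}$ studied by Hutchcroft (2020).

*Double random currents.* A current on a finite graph is a function $\mathbf n$ from the edges to $\{0,1,2,\dots\}$. Its weight is $w(\mathbf n)=\prod_eJ_e^{\mathbf n(e)}/\mathbf n(e)!$. Its set of sources $\partial\mathbf n$ consists of the vertices $x$ with $\sum_{e\ni x}\mathbf n(e)$ odd. Choose two sourceless currents independently, with probabilities proportional to $w$, and call $e$ open if $\mathbf n_1(e)+\mathbf n_2(e)>0$. Denote the resulting percolation measure by $\mathbf P$, and its limit on $G$ by $\mathbf P_\beta$.

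THEOREM 2.2. *On any finite graph, for any set $S$ of vertices and any $o\notin S$,*

$$\big\langle\,\langle\sigma_o\mid\sigma_S\rangle^2\big\rangle\le\mathbf P(o\leftrightarrow S).\tag{2.2}$$

*On any $G$, if all clusters are finite $\mathbf P_\beta$-a.s., then $\mu_\beta$ is extremal.*

On a tree, $\mathbf P_\beta$ is Bernoulli percolation with parameter $\tanh^2\beta$. With the percolation criterion of Lyons (1992), Theorem 2.2 thus recovers the theorem of Pemantle and Peres that zero $L^2$ capacity implies extremality. For trees, (2.2) is also a case of the information-percolation bounds of Abbe and Boix-Adserà (2020) and Polyanskiy and Wu (2020). On graphs with cycles, those bounds concern a different model.

THEOREM 2.3. *Let $G$ be transitive and unimodular. For every $\beta$, the measure $\mu_\beta$ is extremal if and only if all clusters are finite $\mathbf P_\beta$-a.s. The cluster of $o$ has finite expected size for $\beta<\beta_*$, and is infinite with positive probability for $\beta>\beta_*$.*

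The last sentence was known on $\mathbb Z^d$; see Aizenman, Duminil-Copin and Sidoravicius (2015) and Gunaratnam et al. (2026).

*Decay of correlations.* One step of the proof needs no symmetry. Put

$$n_\beta(\varepsilon):=\sup_x\#\{y:C_\beta(x,y)>\varepsilon\}.$$

THEOREM 2.4. *Let $G$ have bounded degree, and suppose that $n_{\beta_1}(\varepsilon)<\infty$ for all $\varepsilon>0$. Then for each $\beta<\beta_1$ there is $c<\infty$ such that*

$$n_\beta(\varepsilon)\le\exp\big(c\log^2(2/\varepsilon)\big)\qquad\text{for all }\varepsilon\in(0,1).$$

*Two temperatures.* The main work is in Theorem 2.1(b). We compare temperatures on the two sides of $\beta_*$ through the mixed bubble

$$B(\beta,s):=\sum_yC_\beta(o,y)\,C_s(o,y).$$

For $s>\beta_*$, we show that $b=B(\beta,s)$ diverges as $\beta\uparrow\beta_*$. We then truncate $C_\beta$ to a nonnegative matrix of norm $O(b\log^2b)$ that still carries half of this sum. A small increase of $s$, together with Theorem 2.4, gains more than the factor $\log^2b$. The sum then exceeds the norm, which is impossible without linear reconstruction.

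Section 3 collects known tools, and Section 4 proves Theorem 2.2. Section 5 treats the mixed bubble, and Section 6 proves Theorem 2.4. Sections 7 and 8 deal with $\beta>\beta_*$ and $\beta=\beta_*$. We end with some questions.

**3. Correlation inequalities and graphical representations.** Inequalities between matrices are entrywise, products are matrix products, and $\|\cdot\|$ is the operator norm on $\ell^2$. The maximal degree is $d$, and sums over $u\sim v$ run over ordered pairs of neighbors. On a finite graph, $C^K$ is the two-point function after deleting the vertex set $K$, with $C^K(x,y)=0$ if $x$ or $y$ is in $K$.

*Spins.* By the Griffiths inequalities, zero-field correlations increase with the couplings, and $C(x,y)C(y,z)\le C(x,z)$. In particular, the correlations of $\mu_\beta$ are increasing limits of finite-volume ones, and are left-continuous in $\beta$. We use three further inequalities on finite graphs.

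Lebowitz (1974) proved that $\partial C(x,y)/\partial J_{uv}\le C(x,u)C(v,y)+C(x,v)C(u,y)$. Since $C_\beta(u,v)\ge\tanh\beta$ for neighbors, it follows that

$$\partial_\beta C_\beta\le(d\coth\beta)\,C_\beta^2.\tag{3.1}$$

The Simon–Lieb inequality, in the form of Duminil-Copin and Tassion (2016), states that for $x\notin K$ and $z\in K$,

$$C_\beta(x,z)\le\beta\sum_{u\sim v,\ v\in K}C^K_\beta(x,u)\,C_\beta(v,z).\tag{3.2}$$

Ding, Song and Sun (2023, Theorem 1.1) proved the upper bound in

$$0\le\tfrac12\big(\langle\sigma_x\mid\sigma_z=1\rangle_h-\langle\sigma_x\mid\sigma_z=-1\rangle_h\big)\le C(x,z).\tag{3.3}$$

The lower bound is the FKG inequality. The field $h$ may have any signs, and may be infinite away from $z$.

*Random clusters.* Let $\phi$ be the free random-cluster measure with cluster weight 2 and edge parameters $1-e^{-2J_e}$; see Grimmett (2006). Giving the clusters independent fair signs produces the Ising measure, so $C(x,y)=\phi(x\leftrightarrow y)$. The measure $\phi$ is positively associated and stochastically increasing in $J$. Given all other edges, $e$ is open with probability at least $\tanh J_e$. For $J\equiv\beta$,

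$$\partial_\beta\phi_\beta(\mathcal A)=(1+\coth\beta)\sum_e\operatorname{Cov}(\omega_e,\mathbf 1_{\mathcal A}).\tag{3.4}$$

Splitting an edge into parallel edges with the same total coupling does not change the law of the spins.

*Currents.* Write $xy$ for $\{x\}\triangle\{y\}$, and $K_v$ for the vertex set of the cluster of $v$. Let $\mathcal Z$ be the total weight of sourceless currents, and put

$$[F]_{A,A'}:=\mathcal Z^{-2}\sum_{\partial\mathbf n_1=A,\ \partial\mathbf n_2=A'}w(\mathbf n_1)w(\mathbf n_2)F(\mathbf n_1+\mathbf n_2).$$

Then $[1]_{A,A'}=\langle\prod_A\sigma_x\rangle\langle\prod_{A'}\sigma_x\rangle$. The switching lemma [see Aizenman (1982)] states that

$$[F\,\mathbf 1_{x\leftrightarrow y}]_{A,A'}=[F\,\mathbf 1_{x\leftrightarrow y}]_{A\triangle xy,\,A'\triangle xy}.\tag{3.5}$$

On the event $K_v=K$, both currents vanish on the edges leaving $K$. The sum therefore factorizes into a part inside $K$ and a part outside $K$.

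Given all parities, an even edge of a current vanishes with probability $1/\cosh\beta$, independently of the others. Hence the open set under $\mathbf P$ has the form

$$\omega_0\cup\eta,\tag{3.6}$$

where $\omega_0$ is the set of edges on which either current is odd, and $\eta$ is an independent Bernoulli$(\tanh^2\beta)$ percolation. The law of the parities is determined by

$$\mathbf E\,(-1)^{\sum_{e\in E'}\mathbf n(e)}=\Big\langle\exp\Big(-2\beta\sum_{xy\in E'}\sigma_x\sigma_y\Big)\Big\rangle .$$

Thus the limit $\mathbf P_\beta$ exists, has the form (3.6) with $\omega_0$ invariant, and is weakly left-continuous in $\beta$. By (3.5), $\mathbf P(x\leftrightarrow y)=C(x,y)^2$ in finite volume, whence

$$\mathbf P_\beta(x\leftrightarrow y)\le C_\beta(x,y)^2.\tag{3.7}$$

*Invariant operators.* Let $G$ be transitive and unimodular. Mass transport gives $(fg)(o,o)=(gf)(o,o)$ for bounded invariant operators $f,g$. If $D$ is bounded, invariant and positive semidefinite, it follows that

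$$\sum_yf(o,y)D(o,y)=(D^{1/2}fD^{1/2})(o,o)\le\|f\|\,D(o,o).\tag{3.8}$$

**4. Percolation and extremality.** Let $H$ be finite and $o\notin S$. For $K$ disjoint from $S$, let $Z_K(\xi)$ be the Ising weight on $H\setminus K$ with $\sigma_S=\xi$, averaged uniformly over the remaining spins. Set

$$u_K:=Z_K(\sigma_S)/Z_\emptyset(\sigma_S),\qquad m:=\langle\sigma_o\mid\sigma_S\rangle .$$

Let $w_K\ge0$ be the total weight of the pairs of sourceless currents on $K$ whose sum connects $K$. Note that $w_{\{o\}}=1$. Inequality (2.2) follows from an identity.

LEMMA 4.1. *With the sum over all $K\ni o$ disjoint from $S$,*

$$\mathbf P(o\leftrightarrow S)=\langle m^2\rangle+\sum_Kw_K\operatorname{Var}(u_K).$$

PROOF. The uniform average $\bar Z_K$ of $Z_K(\xi)$ is the total weight of sourceless currents on $H\setminus K$, and $\langle u_K\rangle=\bar Z_K/\bar Z_\emptyset$. Decomposing according to $K_o$ gives

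$$\mathbf P(o\not\leftrightarrow S)=\sum_Kw_K\langle u_K\rangle^2.\tag{4.1}$$

Now fix $\sigma_S=\xi$. Edges inside $S$ affect neither $u_K$ nor $m$, so delete them. Merge $S$ into one vertex $g$, and give each edge $xz$ with $z\in S$ the signed coupling $J_{xz}\xi_z$. On this graph, $Z_\emptyset$ and $mZ_\emptyset$ are the total weights of currents with sources $\emptyset$ and $og$.

Before normalization, the switching lemma is an identity between absolutely convergent power series, so it holds for signed couplings. It shows that $Z_\emptyset^2(1-m^2)$ is the total weight of sourceless pairs with $o\not\leftrightarrow g$. Decomposing according to $K_o$ once more,

$$1-m^2=\sum_Kw_Ku_K^2.$$

Take expectations and subtract (4.1). □

PROOF OF THEOREM 2.2. It remains to prove the second assertion. Take a finite connected set $\Delta$, numbers $a_x>0$ for $x\in\Delta$, and $X=\sum_\Delta a_x\sigma_x$. Add a vertex $o'$, joined to each $x\in\Delta$ with coupling $a_x$. Primes refer to the enlarged graph. The new vertex tilts the law of the old spins by $\cosh X$, a factor bounded above and below.

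Let $S$ be the set of vertices at distance $r$ from $\Delta$, and apply Lemma 4.1 at $o'$ in a large finite subgraph. Keeping only the term $K=\{o'\}$,

$$\Big\langle\frac{\langle\sinh X\mid\sigma_S\rangle^2}{\langle\cosh X\mid\sigma_S\rangle^2}\Big\rangle'+\operatorname{Var}'\Big(\frac1{\langle\cosh X\mid\sigma_S\rangle}\Big)\le\mathbf P'(\Delta\leftrightarrow S).$$

The event on the right depends only on the restriction of the currents to edges not contained in $\Delta\cup\{o'\}$. The sources of such a restriction form an even subset of $\Delta$. In either graph, the total weight of its sourceless completions is a positive number depending only on this subset. Hence $\mathbf P'(\Delta\leftrightarrow S)\le c\,\mathbf P(\Delta\leftrightarrow S)$ with $c=c(\Delta,a,\beta)$.

Let the subgraph increase to $G$, and then let $r\to\infty$. The right side tends to zero. By the Markov property and backward martingale convergence, the conditional expectations converge to those given the tail field $\mathcal T$. Thus $\langle\sinh X\mid\mathcal T\rangle=0$ and $\langle\cosh X\mid\mathcal T\rangle$ is constant. The functions $e^X$ span all functions of $\sigma_\Delta$. So $\mathcal T$ is independent of every local function, and is trivial. □

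**5. The mixed bubble.** The next lemma is a two-temperature version of the inequality of Aizenman and Graham (1983), and its proof follows their method. On a finite graph, put

$$b_v=b_v(\beta,s):=(C_\beta C_s)(v,v),\qquad b^*:=\max_vb_v .$$

LEMMA 5.1. *On any finite graph, for $0<\beta\le s$,*

$$C_\beta C_s\le b^*\,(C_s+\beta\,\partial_sC_s).$$

PROOF. All brackets are taken at coupling $s$. Fix $x$ and $y$. For $u\sim v$, let

$$\mathcal E_{uv}:=\{x\leftrightarrow u,\ v\leftrightarrow y,\ u\not\leftrightarrow v\},\qquad T_{uv}:=[\mathbf 1_{\mathcal E_{uv}}]_{xy\triangle uv,\,\emptyset}.$$

By (3.5), the derivative of $C_s(x,y)$ with respect to $J_{uv}$ is

$$[1]_{xy\triangle uv,\emptyset}-[1]_{xy,uv}=[\mathbf 1_{u\not\leftrightarrow v}]_{xy\triangle uv,\emptyset}\ge T_{uv}+T_{vu}.$$

Hence $\sum_{u\sim v}T_{uv}\le\partial_sC_s(x,y)$.

Write $C_s(z,y)=[1]_{zy,\emptyset}$. Inside this bracket, bound $C_\beta(x,z)$ by (3.2) with $K=K_z$, unless $x\in K_z$. Since $C^K_\beta\le C^K_s$,

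$$C_\beta(x,z)C_s(z,y)\le C_\beta(x,z)[\mathbf 1_{x\leftrightarrow z}]_{zy,\emptyset}+\beta\sum_{u\sim v}C_\beta(v,z)\big[\mathbf 1_{v\leftrightarrow z}C_s^{K_v}(x,u)\big]_{zy,\emptyset}.$$

By (3.5), the first bracket equals $C_s(x,y)C_s(x,z)$. For the second, we switch the pair $zv$, and then factorize first along $K_v$ and next along $K_u$:

$$\begin{aligned}\big[\mathbf 1_{v\leftrightarrow z}C_s^{K_v}(x,u)\big]_{zy,\emptyset}&=\big[C_s^{K_v}(x,u)\big]_{vy,vz}=[\mathbf 1_{\mathcal E_{uv}}]_{xy\triangle uv,\,vz}\\&=\big[C_s^{K_u}(v,y)\,C_s^{K_u}(v,z)\big]_{xu,\emptyset}\\&\le C_s(v,z)\big[C_s^{K_u}(v,y)\big]_{xu,\emptyset}=C_s(v,z)\,T_{uv}.\end{aligned}$$

Summing over $z$ gives $(C_\beta C_s)(x,y)\le b_xC_s(x,y)+\beta\sum_{u\sim v}b_vT_{uv}$, which proves the lemma. □

Multiplying on the left by $C_\beta$ and reading off the diagonal, we obtain

$$(C_\beta^2C_s)(y,y)\le b^*\,(b_y+\beta\,\partial_sb_y).\tag{5.1}$$

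LEMMA 5.2. *Let $G$ be transitive.*

(a) *If $\beta<\beta_*$, then $\|C_\beta\|<\infty$.*

(b) *If $s>\beta_*$, then $B(\beta,s)\to\infty$ as $\beta\uparrow\beta_*$.*

(c) *If $\beta\le s<s'$, then $(C_\beta^2C_s)(o,o)\le s'B(\beta,s')^2/(s'-s)$.*

PROOF. We work on finite connected induced subgraphs $H$, where $b^*(\beta,s)\le B(\beta,s)$, and then let $H\uparrow G$.

(a) Fix $\beta'\in(\beta,\beta_*)$ and put $B_0=B(\beta',\beta')$. The top eigenvalue $N(s)$ of $C_s$ is simple and has a positive eigenvector. Testing Lemma 5.1, at equal temperatures, against this vector gives $N^2\le B_0(N+\beta'N')$ for $s\le\beta'$. If $N(\beta)\ge2B_0$, then $(-1/N)'\ge1/(2B_0\beta')$ on $[\beta,\beta']$. So in all cases $N(\beta)\le2B_0\beta'/(\beta'-\beta)$, uniformly in $H$.

(b) Suppose that $B(\beta,s)\le B_0<\infty$ for all $\beta<\beta_*$. Put $\kappa=d\coth(\beta_*/2)$. By (3.1) and (5.1),

$$\partial_\beta b_y\le\kappa b^*(b_y+\beta\,\partial_sb_y)$$

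whenever the first parameter lies between $\beta_*/2$ and the second. Choose $t_0>0$ so small that $e^{2\kappa B_0t_0}<2$ and $\beta_*+t_0\le s(1-2\kappa B_0t_0)$. Choose $\beta_0\in[\beta_*/2,\beta_*)$ with $\beta_0+t_0>\beta_*$, and follow the path

$$t\mapsto\big(\beta_0+t,\ s(1-2\kappa B_0t)\big),\qquad0\le t\le t_0 .$$

As long as $b^*\le2B_0$, we have $db_y/dt\le2\kappa B_0b_y$, so $b^*\le B_0e^{2\kappa B_0t}<2B_0$. By continuity this persists up to $t_0$. Therefore $B(\beta_0+t_0,\beta_0+t_0)\le2B_0$, contradicting (2.1).

(c) Average (5.1) over the second parameter in $[s,s']$. The left side is nondecreasing in that parameter. The average of the right side is at most $B(\beta,s')^2(1+\beta/(s'-s))$. □

PROOF OF THEOREM 2.1(a). Boundedness is Lemma 5.2(a). By (3.7), clusters have finite expected size under $\mathbf P_\beta$, so Theorem 2.2 applies. □

**6. A rate of decay.** In this section we prove Theorem 2.4. Fix $\beta<\beta'<\beta_1$ and put $\varepsilon_0=(\beta'-\beta)/(4\beta')$. We work on a finite induced subgraph $H$. The letter $c$ denotes finite constants that depend only on $d,\beta,\beta',\beta_1$ and the function $n_{\beta_1}$. For a nonempty vertex set $W$, let

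$$U(W):=\{x:\phi_{\beta'}(x\leftrightarrow W)\ge\varepsilon_0\}.$$

LEMMA 6.1. *If $x\notin U(W)$, there is a set $K\supseteq W$ with $x\notin K$ and*

$$\beta\sum_{u\sim v,\ v\in K}C_\beta^K(x,u)\le\tfrac12 .$$

LEMMA 6.2. *For every nonempty $W$, we have $|U(W)|\le c\,|W|\log^3(2|W|)$.*

PROOF OF THEOREM 2.4. Fix any vertex $z$, and for $k\ge1$ let $L_k=\{y:C_\beta(z,y)>2^{-k}\}$. Let $W$ consist of $L_k$ and its neighbors. For $x\notin U(W)$, apply (3.2) with the set $K$ from Lemma 6.1. Each $v$ that contributes has a neighbor outside $W$, so $v\notin L_k$. Hence $C_\beta(x,z)\le2^{-k-1}$.

Thus $L_{k+1}\subseteq U(W)$. By Lemma 6.2, the numbers $\ell_k=\log(2|L_k|)$ satisfy $\ell_{k+1}\le\ell_k+c\sqrt{\ell_k}$. Since $|L_1|\le n_{\beta_1}(1/2)$, we get $\ell_k\le ck^2$. Now let $H\uparrow G$. □

The first lemma adapts an argument of Duminil-Copin and Tassion (2016).

PROOF OF LEMMA 6.1. Let $\mathcal A=\{x\leftrightarrow W\}$, and let $\mathcal P_e$ be the event that $e$ is closed and pivotal for $\mathcal A$. The disjoint union $\mathcal A\cup\mathcal P_e$ is increasing, so positive association gives

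$$\operatorname{Cov}(\omega_e,\mathbf 1_{\mathcal A})\ge-\operatorname{Cov}(\omega_e,\mathbf 1_{\mathcal P_e})=\phi_s(\omega_e=1)\,\phi_s(\mathcal P_e).$$

Let $\mathcal K$ be the set of vertices connected to $W$. Given $\mathcal K$, the configuration outside it has the free random-cluster law. By (3.4),

$$\partial_s\phi_s(\mathcal A)\ge\sum_e\phi_s(\mathcal P_e)=\phi_s\Big[\mathbf 1_{x\notin\mathcal K}\sum_{u\sim v,\ v\in\mathcal K}C_s^{\mathcal K}(x,u)\Big].$$

For some $s\in[\beta,\beta']$, the left side is at most $\varepsilon_0/(\beta'-\beta)=1/(4\beta')$. Also $\phi_s(x\notin\mathcal K)\ge1/2$. So the inner sum is at most $1/(2\beta')$ for some value of $\mathcal K$ not containing $x$. □

The idea behind Lemma 6.2 is that about $\log|U(W)|$ cuts, each of free energy cost $O(|W|)$, suffice to separate all weakly correlated pairs in $U(W)$. To measure the cost of a cut, let $F(h)=\log\langle e^{h\cdot\sigma}\rangle$. For nonnegative vectors $a,a'$, define

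$$\begin{aligned}\Psi_h(a,a')&:=\tfrac14\big[F(h+a+a')+F(h-a-a')-F(h+a-a')-F(h-a+a')\big]\\&=\tfrac14\int_{-1}^1\!\int_{-1}^1\operatorname{Cov}_{h+\alpha a+\alpha'a'}(a\cdot\sigma,\ a'\cdot\sigma)\,d\alpha\,d\alpha'.\end{aligned}\tag{6.1}$$

LEMMA 6.3. *On any finite graph, $\Psi_0$ is nondecreasing in $a$ and $a'$, and $\Psi_h\le\Psi_0$ for every $h$. For integers $k\ge1$, we have $\Psi_0(ka,ka')\le k^2\Psi_0(a,a')$.*

PROOF. Add vertices $g$ and $g'$, joined to each $x$ with couplings $a_x$ and $a'_x$. Summing out the old spins in the field $h$ leaves two spins with coupling $\Psi_h$ and some fields. For $h=0$ these fields vanish, so $C(g,g')=\tanh\Psi_0$, and monotonicity follows from the Griffiths inequalities.

For general $h$, put a field at $g$ that cancels the induced one. Then (3.3) reads $\tanh\Psi_h\le\tanh\Psi_0$.

Finally, $\Psi_0(ka,ka')$ is the integral in (6.1), with $h=0$, taken over $[-k,k]^2$. Cut this square into $k^2$ translates of $[-1,1]^2$. Each contributes $\Psi_h(a,a')$ for some $h$. □

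PROOF OF LEMMA 6.2. Spins are taken at coupling $\beta_1$. Choose an integer $k$ with $\delta:=\beta_1/k\le\beta_1-\beta'$. A greedy choice gives a set $U\subseteq U(W)$ of size $N\ge|U(W)|/n_{\beta_1}(\varepsilon_0^2/2)$ such that $C_{\beta_1}(x,y)\le\varepsilon_0^2/2$ for distinct $x,y\in U$.

*Step 1: the cost of a cut.* Let $K^+$ and $K^-$ be disjoint sets. Give coupling $t$ to the edges meeting $K^+\cup K^-$, and coupling $\beta_1$ to the others. Let $Z^{+\pm}$ be the partition function with spins $+1$ on $K^+$ and $\pm1$ on $K^-$, and put $\tau_t=\log(Z^{++}/Z^{+-})$. Then

$$\tau_t=2t\cdot\#\{\text{edges from }K^+\text{ to }K^-\}+2\Psi_0(ta,ta'),$$

where $\Psi_0$ is computed on $H\setminus(K^+\cup K^-)$, and $a,a'$ count neighbors in $K^+,K^-$. Lemma 6.3 gives $\tau_{\beta_1}\le k^2\tau_\delta$.

On $H$ itself, $\Psi_0(\lambda\mathbf 1_{K^+},\lambda\mathbf 1_{K^-})$ increases to $\tau_{\beta_1}/2$ as $\lambda\to\infty$. Thus for all $V^\pm\subseteq K^\pm$, all $\lambda>0$ and all $h$,

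$$\Psi_h(\lambda\mathbf 1_{V^+},\lambda\mathbf 1_{V^-})\le\tfrac12k^2\,\tau_\delta(K^+,K^-).\tag{6.2}$$

*Step 2: a cheap random cut.* Split every edge into a strong edge of coupling $\beta_1-\delta$ and a weak edge of coupling $\delta$. Sample the random-cluster configuration and the spins together. Let $\mathcal K$ be the set joined to $W$ by open strong edges, and let $K^\pm=\{x\in\mathcal K:\sigma_x=\pm1\}$.

Condition on $\mathcal K$ and on the states of the strong edges meeting it. Then $\sigma_{\mathcal K}$ ranges over the configurations that are constant on each strong cluster. There are at most $2^{|W|}$ of these, and they include the all-plus configuration. Summing out the other edges shows that their conditional law $\pi$ is proportional to the partition function with coupling $\delta$ on edges meeting $\mathcal K$. Therefore

$$\tau_\delta(K^+,K^-)=\log\frac{\pi(+)}{\pi(\sigma_{\mathcal K})}\le-\log\pi(\sigma_{\mathcal K}).$$

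The entropy of $\pi$ is at most $|W|\log2$, so $\mathbf E\,\tau_\delta(K^+,K^-)\le|W|$.

The strong edges dominate $\phi_{\beta'}$. By positive association, two distinct points $x,y\in U$ both lie in $\mathcal K$ with probability at least $\varepsilon_0^2$. They are in the same cluster of the full configuration with probability at most $\varepsilon_0^2/2$. So with probability at least $\varepsilon_0^2/4$ the cut *separates* them, meaning that one lies in $K^+$ and the other in $K^-$.

Take $j=\lceil4\varepsilon_0^{-2}\log(4N^2)\rceil$ independent cuts $(K_i^+,K_i^-)$. With probability at least $3/4$, every pair in $U$ is separated by one of them. With probability at least $1/2$, their costs $\tau_\delta$ sum to at most $2j|W|$. Fix an outcome with both properties, and put $V_i^\pm=K_i^\pm\cap U$.

*Step 3: a random field.* Let $\lambda=\varepsilon_0/(2(j+1))$. Take independent uniform variables $\alpha_0,\alpha_i^\pm$ on $[-1,1]$, and set

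$$h=\lambda(j+1)\alpha_0\mathbf 1_U+\lambda\sum_{i=1}^j\big(\alpha_i^+\mathbf 1_{V_i^+}+\alpha_i^-\mathbf 1_{V_i^-}\big).$$

We estimate $\mathbf E\operatorname{Var}_h(M)$ in two ways, where $M=\sum_{x\in U}\sigma_x$.

All covariances are nonnegative, and every pair is separated by some cut. Integrating first over $\alpha_i^\pm$ and using (6.1) and (6.2),

$$\mathbf E\operatorname{Var}_h(M)\le N+2\sum_i\mathbf E\operatorname{Cov}_h\big(\mathbf 1_{V_i^+}\cdot\sigma,\ \mathbf 1_{V_i^-}\cdot\sigma\big)\le N+\frac{2jk^2|W|}{\lambda^2}.\tag{6.3}$$

For a lower bound, integrate first over $\alpha_0$. We have $\partial\langle M\rangle_h/\partial\alpha_0=(\varepsilon_0/2)\operatorname{Var}_h(M)$. Moreover $h\ge\lambda\mathbf 1_U$ when $\alpha_0=1$, and $h\le-\lambda\mathbf 1_U$ when $\alpha_0=-1$. Monotonicity in the field and convexity of $F$ give

$$\frac{\varepsilon_0}2\,\mathbf E\operatorname{Var}_h(M)\ge\langle M\rangle_{\lambda\mathbf 1_U}\ge\frac{F(\lambda\mathbf 1_U)}\lambda .$$

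At most $|W|$ clusters meet $W$, so Jensen's inequality yields

$$e^{F(\lambda\mathbf 1_U)}=\phi_{\beta_1}\Big[\prod_{\text{clusters }K}\cosh(\lambda|K\cap U|)\Big]\ge2^{-|W|}e^{\lambda\varepsilon_0N}.$$

Hence $\mathbf E\operatorname{Var}_h(M)\ge2N-|W|/\lambda^2$. Comparing with (6.3),

$$N\le3jk^2|W|/\lambda^2\le c\,|W|\log^3(2N).$$

This implies first that $N\le c|W|^2$, and then that $N\le c|W|\log^3(2|W|)$. □

**7. Above the threshold.** Let $G$ be transitive and unimodular. We need three more lemmas.

LEMMA 7.1. *Suppose that linear reconstruction fails at $\beta_1$, or that $\mu_{\beta_1}$ is a factor of i.i.d. Then $n_{\beta_1}(\varepsilon)<\infty$ for all $\varepsilon>0$, and every invariant matrix $f\ge0$ satisfies*

$$\sum_yf(o,y)\,C_{\beta_1}(o,y)\le\|f\|.\tag{7.1}$$

LEMMA 7.2. *For $\beta<\beta_*$ and $0<t\le1$, the entrywise positive part of $C_\beta-tC_\beta^2$ has norm at most $1/t$.*

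LEMMA 7.3. *If $s<s'$, there is $\gamma>0$ such that $C_s(x,y)\le C_{s'}(x,y)^{1+\gamma}$ for all $x,y$.*

PROOF OF THEOREM 2.1(b). Suppose that a hypothesis of Lemma 7.1 holds at some $\beta_1>\beta_*$. Fix $\beta_*<s_1<s_2<s_3<\beta_1$. For $\beta<\beta_*$, (7.1) and Lemma 5.2(a) give $B(\beta,s_2)\le\|C_\beta\|<\infty$. By Lemma 5.2(b), we can make $b_0=B(\beta,s_1)$ as large as we wish by taking $\beta$ close to $\beta_*$.

We first find a point at which $B(\beta,\cdot)$ grows slowly. Starting from $s=s_1$, repeatedly replace $s$ by $s'=s+1/\log^2B(\beta,s)$, and stop as soon as $B(\beta,s')\le2B(\beta,s)$. The steps have total length at most

$$\sum_{i\ge0}(\log b_0+i\log2)^{-2},$$

which is less than $s_2-s_1$ for large $b_0$. Since $B(\beta,s_2)<\infty$, the procedure stops. For the final $s$, put $b=B(\beta,s)\ge b_0$. Lemma 5.2(c) gives

$$(C_\beta^2C_s)(o,o)\le4s_2\,b^2\log^2b .$$

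Let $1/t=8s_2b\log^2b$ and $f=(C_\beta-tC_\beta^2)_+$. This matrix is invariant, has entries in $[0,1]$, and has norm at most $1/t$ by Lemma 7.2. It satisfies

$$\sum_yf(o,y)C_s(o,y)\ge b-t\,(C_\beta^2C_s)(o,o)\ge b/2.\tag{7.2}$$

Take $\gamma$ from Lemma 7.3 for the pair $s_2<s_3$, and let $\varepsilon=(\log b)^{-3/\gamma}$. If $C_{s_3}(o,y)\le\varepsilon$, then $C_s(o,y)\le\varepsilon^\gamma C_{\beta_1}(o,y)$. There are at most $n_{s_3}(\varepsilon)$ other vertices $y$. By (7.1) and Theorem 2.4,

$$\sum_yf(o,y)C_s(o,y)\le\frac{\varepsilon^\gamma}t+n_{s_3}(\varepsilon)\le\frac{8s_2b}{\log b}+\exp\big(c(\log\log b)^2\big),$$

where $c$ does not depend on $\beta$. For large $b_0$ this contradicts (7.2). □

We now prove the lemmas.

PROOF OF LEMMA 7.1. It suffices to show that $C=C_{\beta_1}$ is a uniform entrywise limit of bounded, invariant, positive semidefinite operators. Indeed, their rows are square summable, so $C(o,\cdot)$ vanishes at infinity. Inequality (3.8) passes to the limit when $f$ has finite range. Truncating a nonnegative matrix does not increase its norm, so (7.1) follows in general.

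For a factor of i.i.d., take the covariance matrix of the conditional expectations of $\sigma_x$ given the labels within distance $r$ of $x$. It has finite range, and it converges uniformly to $C$.

Suppose instead that linear reconstruction fails. In $L^2(\mu_{\beta_1})\oplus\ell^2(V)$, let $\mathcal N_t$ be the closure of the set of vectors $(a\cdot\sigma,\ a/\sqrt t)$ with $a$ finitely supported. Let $v_x$ be the component of $(\sigma_x,0)$ orthogonal to $\mathcal N_t$, and let $D_t$ be the Gram matrix of the $v_x$. It is invariant and positive semidefinite. Since $\|\sum a_xv_x\|^2\le\|a\|_2^2/t$, it is bounded.

The difference $C-D_t$ is the Gram matrix of the projections onto $\mathcal N_t$. Its entries are therefore at most $q_t^2$ in absolute value, where

$$q_t=\sup\big\{\langle\sigma_o\,(a\cdot\sigma)\rangle:\ \langle(a\cdot\sigma)^2\rangle+\|a\|_2^2/t\le1\big\}.$$

Any admissible $a$ has $\|a\|_2\le\sqrt t$. Deleting its coordinates in a fixed ball thus changes $a\cdot\sigma$ by $O(\sqrt t)$. If $q_t$ did not tend to zero with $t$, linear reconstruction would hold. □

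The next proof combines (3.3) with the covariance bound for randomly revealed spins that is familiar from stochastic localization; compare El Alaoui and Montanari (2022).

PROOF OF LEMMA 7.2. The norm is lower semicontinuous under entrywise limits, so we may work on a finite graph. Let $S$ contain each vertex independently with probability $t$, and put

$$D(x,y)=\mathbf E\operatorname{Cov}(\sigma_x,\sigma_y\mid S,\sigma_S).$$

This matrix is positive semidefinite, and its entries are nonnegative by the FKG inequality. Conditional expectation minimizes mean square error, so for any real vector $a$,

$$a\cdot Da\le\mathbf E\Big(a\cdot\sigma-t^{-1}\sum_{x\in S}a_x\sigma_x\Big)^2=\frac{1-t}t\|a\|_2^2 .$$

Hence $\|D\|\le1/t$.

Fix $S$ and reveal its spins one at a time. When $\sigma_z$ is revealed, the conditional mean of $\sigma_x$ changes by a predictable multiple of $\sigma_z$ minus its conditional mean. By (3.3), the multiplier lies in $[0,C(x,z)]$. Orthogonality of martingale increments gives

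$$\big\langle\langle\sigma_x\mid\sigma_S\rangle\langle\sigma_y\mid\sigma_S\rangle\big\rangle\le\sum_{z\in S}C(x,z)C(z,y).$$

Averaging over $S$ yields $D\ge C-tC^2$. Thus $0\le(C-tC^2)_+\le D$, and the norm bound follows. □

Lemma 7.3 is a form of an inequality of Grimmett and Piza (1997). We give the short argument.

PROOF OF LEMMA 7.3. Work on a finite connected graph. Let $\delta=(s'-s)/2$ and $t\in[s,s+\delta]$. Let $R(\omega)$ be the least number of edges that must be opened to join $x$ to $y$. The function $|\omega|+R$ is increasing, and $R=0$ on $\{x\leftrightarrow y\}$. Positive association and (3.4) therefore give

$$\partial_t\log C_t(x,y)\ge\phi_t[R].$$

Split the coupling $s'$ into $t$ and $s'-t\ge\delta$. The edges of the first kind dominate $\phi_t$. Given these, the edges of the second kind dominate Bernoulli$(\tanh\delta)$ percolation. So

$$C_{s'}(x,y)\ge\phi_t\big[(\tanh\delta)^R\big]\ge(\tanh\delta)^{\phi_t[R]}.$$

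Combine the two displays and integrate over $t$. This proves the lemma with $\gamma=\delta/\log\coth\delta$. □

**8. At the threshold.** Let $G$ again be transitive and unimodular, and let $p_k$ be the $k$-step transition matrix of simple random walk. The next lemma applies at $\beta_*$ a method that Hutchcroft (2023) developed to prove continuity at $\beta_c$. The two-arm estimate in it goes back to Aizenman, Kesten and Newman (1987).

LEMMA 8.1. *Suppose that $\beta_*<\infty$ and that $\varepsilon_k:=\sum_yp_{2k}(o,y)C_{\beta_*}(o,y)$ tends to zero. Then all clusters are finite $\mathbf P_{\beta_*}$-a.s.*

PROOF. Let $\beta\in[\beta_*/2,\beta_*)$, so that all clusters are finite under $\mathbf P_\beta$. Constants below do not depend on $\beta$. Use the representation (3.6), and put $q=\tanh^2\beta$. Let $\mathcal D_e$ be the event that the endpoints of $e$ lie in different clusters, each with at least $n$ vertices. We claim that

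$$\mathbf P_\beta(\mathcal D_e)\le c/\sqrt n.\tag{8.1}$$

Let $\Phi_e$ be the sum of $\min(|K|/n,1)$ over the clusters $K$ meeting $e$. Opening $e$ never increases $\Phi_e$, and on $\mathcal D_e$ it decreases $\Phi_e$ by one. Thus $q(1-q)\mathbf P_\beta(\mathcal D_e)\le\mathbf E[(q-\eta_e)\Phi_e]$.

Let $x$ send to $y$ the signed mass

$$\sum_{e\ni x}(q-\eta_e)\,\frac{\mathbf 1\{e\text{ meets }K_y\}}{\max(|K_y|,n)}.$$

The total absolute mass sent by $x$ is at most $2d$, so mass transport applies. It gives

$$\sum_{e\ni o}\mathbf E[(q-\eta_e)\Phi_e]=2\,\mathbf E\bigg[\frac{\sum_{e\text{ meets }K_o}(q-\eta_e)}{\max(|K_o|,n)}\bigg].$$

Given $\omega_0$, explore $K_o$ by examining the edges that meet it one at a time. The numerator is the value of a random walk $(Y_i)$, with centered steps bounded by one, at a time at most $d|K_o|$. The right side is therefore at most $2d\,\mathbf E\sup_i|Y_i|/\max(i,n)$. Doob's inequality on dyadic blocks bounds this by $c/\sqrt n$, proving (8.1).

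Let $I_y$ be the indicator of $\{|K_y|\ge n\}$, and fix a path of length at most $2k$ from $o$ to $y$. Suppose that $I_o=I_y=1$ and $o\not\leftrightarrow y$. Set $\eta_e=1$ successively along the path. Just before the two clusters merge, $\mathcal D_e$ holds for the next edge $e$. By (3.7) and (8.1),

$$\mathbf E[I_oI_y]\le C_{\beta_*}(o,y)+2k\,q^{-2k}c/\sqrt n .$$

Jensen's inequality and mass transport now give

$$\mathbf P_\beta(|K_o|\ge n)^2\le\mathbf E\Big(\sum_yp_k(o,y)I_y\Big)^2=\sum_yp_{2k}(o,y)\,\mathbf E[I_oI_y]\le\varepsilon_k+\frac{c_k}{\sqrt n}.$$

The event on the left is local, so left-continuity extends the bound to $\beta_*$. Let $n\to\infty$ and then $k\to\infty$. □

PROOF OF THEOREM 2.1(c). Nonamenability means that $\rho:=\|p_1\|<1$. For $\beta<\beta_*$, Lemma 5.2(a) and (3.8) give

$$\sum_yp_k(o,y)C_\beta(o,y)\le\rho^k .$$

The case $k=1$ yields $\tanh\beta\le\rho$, so $\beta_*<\infty$. By left-continuity, $\varepsilon_k\le\rho^{2k}$. Lemma 8.1 and Theorem 2.2 show that $\mu_{\beta_*}$ is extremal. Parts (a) and (b) cover all other $\beta$. □

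PROOF OF THEOREM 2.3. For $\beta<\beta_*$, use (3.7) and Theorem 2.1(a). For $\beta>\beta_*$, use Theorems 2.1(b) and 2.2. At $\beta_*$, one implication is Theorem 2.2. For the other, suppose that $\mu_{\beta_*}$ is extremal. By Lemma 7.1, $C_{\beta_*}(o,\cdot)$ vanishes at infinity. Since $G$ is infinite, $p_{2k}(o,y)\to0$ for each $y$. Hence $\varepsilon_k\to0$, and Lemma 8.1 applies. □

**9. Concluding remarks.** Unimodularity entered only through (3.8) and the mass transports in Section 8. We expect Theorem 2.1 to hold for all transitive graphs, but (3.8) is false without unimodularity. For amenable graphs, Theorem 2.3 gives a criterion at the critical point, but we have not decided which alternative occurs there.

On nonamenable graphs, our results do not show that $\beta_c<\beta_*$. The corresponding inequality $p_c<p_{2\to2}$ for Bernoulli percolation was proved by OpenAI (2026b).

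Finally, we ask whether (2.2) can be reversed up to a universal constant on all finite graphs. On trees with bounded couplings, the two sides vanish in the limit under the same capacity criterion. A reverse inequality would extend the first assertion of Theorem 2.3 to graphs with no symmetry at all.

## REFERENCES

Abbe, E. and Boix-Adserà, E. (2020). An information-percolation bound for spin synchronization on general graphs. *Ann. Appl. Probab.* **30**.

Aizenman, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models. *Comm. Math. Phys.* **86**.

Aizenman, M., Duminil-Copin, H. and Sidoravicius, V. (2015). Random currents and continuity of Ising model's spontaneous magnetization. *Comm. Math. Phys.* **334**.

Aizenman, M. and Graham, R. (1983). On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. *Nuclear Phys. B* **225**.

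Aizenman, M., Kesten, H. and Newman, C. M. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* **111**.

Bleher, P. M., Ruiz, J. and Zagrebnov, V. A. (1995). On the purity of the limiting Gibbs state for the Ising model on the Bethe lattice. *J. Stat. Phys.* **79**.

Ding, J., Song, J. and Sun, R. (2023). A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* **186**.

Duminil-Copin, H. and Tassion, V. (2016). A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* **343**.

El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory* **68**.

Evans, W., Kenyon, C., Peres, Y. and Schulman, L. J. (2000). Broadcasting on trees and the Ising model. *Ann. Appl. Probab.* **10**.

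Grimmett, G. (2006). *The Random-Cluster Model*. Springer.

Grimmett, G. and Piza, M. (1997). Decay of correlations in random-cluster models. *Comm. Math. Phys.* **189**.

Gunaratnam, T. S., Panagiotis, C., Panis, R. and Severo, F. (2026). Supercritical sharpness for Ising double random currents. arXiv:2610.20583.

Hutchcroft, T. (2020). The $L^2$ boundedness condition in nonamenable percolation. *Electron. J. Probab.* **25**.

Hutchcroft, T. (2023). Continuity of the Ising phase transition on nonamenable groups. *Comm. Math. Phys.* **404**.

Ioffe, D. (1996). Extremality of the disordered state for the Ising model on general trees. In *Trees*, Progr. Probab. **40**. Birkhäuser.

Kesten, H. and Stigum, B. P. (1966). Additional limit theorems for indecomposable multidimensional Galton–Watson processes. *Ann. Math. Statist.* **37**.

Lebowitz, J. L. (1974). GHS and other inequalities. *Comm. Math. Phys.* **35**.

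Lyons, R. (1992). Random walks, capacity and percolation on trees. *Ann. Probab.* **20**.

Lyons, R. (2000). Phase transitions on nonamenable graphs. *J. Math. Phys.* **41**.

Lyons, R. (2017). Factors of IID on trees. *Combin. Probab. Comput.* **26**.

OpenAI (2026a). The sharp factor-of-IID threshold for the free Ising model on regular trees. Preprint, github.com/openai/math.

OpenAI (2026b). Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math.

Pemantle, R. and Peres, Y. (2010). The critical Ising model on trees, concave recursions and nonlinear capacity. *Ann. Probab.* **38**.

Polyanskiy, Y. and Wu, Y. (2020). Application of the information-percolation method to reconstruction problems on graphs. *Math. Stat. Learn.* **2**.

Raoufi, A. (2020). Translation-invariant Gibbs states of the Ising model: general setting. *Ann. Probab.* **48**.

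Schonmann, R. H. (2001). Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. *Comm. Math. Phys.* **219**.

Wu, C. C. (2000). Ising models on hyperbolic graphs II. *J. Stat. Phys.* **100**.
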